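# Groups of cost greater than one are properly proximal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group is properly proximal if its cost is greater than one, or if it has an unbounded quasi-cocycle into a mixing nonamenable representation. In particular, every countable group with positive first $\ell^2$-Betti number is properly proximal. We also prove that all Bernoulli shifts of nonamenable, non-properly proximal groups are $\mathcal U_{\rm fin}$-cocycle superrigid. None of these results assumes exactness or finite generation. Finally, for every $n\ge2$ we construct a finitely generated, non-properly proximal group with infinite $n$-th $\ell^2$-Betti number.

## 1. Introduction

Throughout, $\Gamma$ is a countably infinite group. Put
$$\mathbb S(\Gamma)=\{f\in\ell^\infty\Gamma:\ f(yu)-f(y)\to0\text{ as }y\to\infty,\text{ for every }u\in\Gamma\}.$$
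The group is *properly proximal*, in the sense of Boutonnet, Ioana and Peterson [BIP], if $\mathbb S(\Gamma)$ has no left-invariant state.

### Previous results

* Groups with a proper cocycle into a nonamenable representation are properly proximal [BIP].
* Ding [D] proved that **exact** groups with $\beta_1^{(2)}>0$ are properly proximal. He deduced this from superrigidity of $\mathbb T$-valued cocycles of Bernoulli shifts with diffuse base. He proved that superrigidity for exact groups with a nonamenable, non-properly proximal, wq-normal subgroup.
* Osin, Toyosawa and Yang [OTY] proved proper proximality for acylindrically hyperbolic groups and, in their §4, for **finitely generated** groups with $\beta_1^{(2)}>0$.
* Inner amenable groups are not properly proximal [BIP]. For this smaller class, Tucker-Drob proved fixed price one and, in the nonamenable case, Bernoulli cocycle superrigidity [T1]. He recently proved that all their $\ell^2$-Betti numbers vanish [T2].

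### New results

The *cost* of $\Gamma$ is the infimum of the costs of its free probability measure preserving (p.m.p.) actions.

**Theorem A.** *If $\operatorname{cost}(\Gamma)>1$, then $\Gamma$ is properly proximal.*

Gaboriau [G2] proved that $\beta_1^{(2)}(\Gamma)\le\operatorname{cost}(\Gamma)-1$ and asked whether equality always holds. We therefore obtain the following.

**Corollary.** *Every countable group with $\beta_1^{(2)}>0$ is properly proximal. Gaboriau's equality holds for every non-properly proximal group.*

A unitary representation $(\pi,\mathcal H)$ is *mixing* if $\pi(y)\to0$ weakly as $y\to\infty$. It is *nonamenable* if $\mathbb B(\mathcal H)$ has no $\operatorname{Ad}\pi(\Gamma)$-invariant state. A *quasi-cocycle* is a map $c:\Gamma\to\mathcal H$ with $\sup_{g,h}\|c(gh)-c(g)-\pi(g)c(h)\|<\infty$.

**Theorem B.** *If $\Gamma$ has an unbounded quasi-cocycle into a mixing nonamenable representation, then $\Gamma$ is properly proximal.*

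The case of the regular representation already covers all groups with $\beta_1^{(2)}>0$ and, by [HO], all acylindrically hyperbolic groups.

Let $\mathcal U_{\rm fin}$ be the class of closed subgroups of unitary groups of tracial von Neumann algebras with separable predual. It contains all countable groups and all compact metrizable groups. An infinite subgroup $H\le\Gamma$ is *wq-normal* if, whenever $H\le H'\lneq\Gamma$, some $g\notin H'$ makes $gH'g^{-1}\cap H'$ infinite. The case $H=\Gamma$ is allowed.

**Theorem C.** *Suppose that $\Gamma$ has a nonamenable, non-properly proximal, wq-normal subgroup. Then every cocycle of a Bernoulli shift of $\Gamma$ with values in a group in $\mathcal U_{\rm fin}$ is cohomologous to a homomorphism.*

The Corollary and [T2] suggest that all $\ell^2$-Betti numbers of a non-properly proximal group might vanish. This fails in every degree above one.

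**Theorem D.** *For every $n\ge2$ there is a finitely generated, non-properly proximal group with an $n$-dimensional classifying space and $\beta_n^{(2)}=\infty$.*

By [T2] and Gaboriau's proportionality theorem [G2], these groups are not measure equivalent to any inner amenable group.

Theorem A concerns the infimal cost and does not assert fixed price. We do not know a group of cost greater than one with $\beta_1^{(2)}=0$. We also leave open whether a group as in Theorem D can be exact.

## 2. The boundary mean

Let $\partial\Gamma=\beta\Gamma\setminus\Gamma$, with its commuting left and right actions $x\mapsto sxu$. For $x\in\partial\Gamma$, we write $\lim_{y\to x}$ for the limit along the ultrafilter $x$. A set is *bi-invariant* if it is invariant under both actions.

By [BIP, Theorem 4.3], $\Gamma$ fails to be properly proximal if and only if there is a left-invariant state $\mathfrak m$ on the algebra of right-invariant elements of $C(\partial\Gamma)^{**}$. We call such an $\mathfrak m$ a *boundary mean*.

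Bounded Borel functions define elements of $C(\partial\Gamma)^{**}$ by integration against Radon measures. Thus $\mathfrak m$ can be evaluated on right-invariant bounded Borel functions and on right-invariant Borel sets. It is only finitely additive.

**Lemma 2.1.** *Let $\Gamma$ be nonamenable with boundary mean $\mathfrak m$, and let $K\subset\partial\Gamma$ be a bi-invariant Borel set. Let $b_i:\Gamma\to\ell^1(\Gamma)_+$, $i\in\mathbb N$, be bounded maps. Suppose that for all $x\in K$ and $s,u\in\Gamma$,*
$$\frac{\lim_{y\to x}\|b_i(syu)-s\,b_i(y)\|_1}{\lim_{y\to x}\|b_i(y)\|_1}\longrightarrow0\qquad(i\to\infty),$$
*the denominators being positive. Then $\mathfrak m(K)=0$.*

*Proof.* Let $\nu_i(y)=b_i(y)/\|b_i(y)\|_1$, or any probability measure if $b_i(y)=0$. When $b_i(y)\ne0$,
$$\|\nu_i(syu)-s\nu_i(y)\|_1\le2\|b_i(syu)-sb_i(y)\|_1/\|b_i(y)\|_1.$$
For $\phi\in\ell^\infty\Gamma$ put $\Phi_i(\phi)(x)=1_K(x)\lim_{y\to x}\langle\phi,\nu_i(y)\rangle$. The functions
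$$x\mapsto\Phi_i(s\phi)(sxu)-\Phi_i(\phi)(x)$$
are uniformly bounded and tend to zero pointwise. By dominated convergence, they tend to zero weak\* in $C(\partial\Gamma)^{**}$.

A point-weak\* cluster point $\Phi$ of $(\Phi_i)$ is therefore positive and left-equivariant, and its values are right-invariant. So $\mathfrak m\circ\Phi$ is an invariant positive functional on $\ell^\infty\Gamma$. It vanishes by nonamenability, and its value at $1$ is $\mathfrak m(K)$. ∎

## 3. Cost: proof of Theorem A

We build sparse random families of disjoint subsets of $\Gamma$, which we call cells. If some cell accumulates at a boundary point, we obtain an equivariant random choice of a cell, and a cost estimate shows that such points have mean zero. The remaining points are handled by Lemma 2.1, using the finite sets along which two cells touch.

The iteration that produces the cells is a variant of the construction of Hutchcroft and Pete [HP]. Joining sets that touch infinitely often by sparse independent edges is a standard device; see, for example, [FMW].

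### 3.1. A reduction

An *invariant random graph* is a random graph on the vertex set $\Gamma$ whose law is left-invariant. Its cost is $\frac12\mathbb E\deg(e)$. For finite $S\subset\Gamma$, let $\kappa(S)$ be the infimum of the costs of invariant random graphs in which $e$ is almost surely connected to every $s\in S$.

**Lemma 3.1.** *If $\Gamma$ is nonamenable and $\kappa(S)\le1$ for every finite $S$, then $\operatorname{cost}(\Gamma)=1$.*

*Proof.* We use two standard facts [G1, KM].

* Every aperiodic countable p.m.p. equivalence relation contains an aperiodic hyperfinite subrelation. The latter has cost one and has complete sections of arbitrarily small measure.
* If $B$ is a complete section of such a relation $\mathcal R$ on $(X,\nu)$, then $\operatorname{cost}(\mathcal R|_B)=\operatorname{cost}(\mathcal R)-1+\nu(B)$. Here the left side is computed with the unnormalized measure $\nu|_B$.

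Choose finite sets $S_n\uparrow\Gamma$, $n\geq 1$, with $\langle S_1\rangle$ infinite, and fix $\epsilon>0$. Choose graphs as in the definition of $\kappa(S_n)$, with costs at most $1+\epsilon2^{-n}$. Realize them all as factors of one free p.m.p. action. They generate subrelations $\mathcal R_n$ of its orbit relation, and $\mathcal R_n$ contains the orbit relation of $\langle S_n\rangle$.

Let $\mathcal E$ be an aperiodic hyperfinite subrelation of the orbit relation of $\langle S_1\rangle$. Choose complete sections $B_n$ of $\mathcal E$ with $\nu(B_n)\le\epsilon2^{-n}$. Then $\operatorname{cost}(\mathcal R_n|_{B_n})\le2\epsilon2^{-n}$. These restrictions and $\mathcal E$ generate the whole orbit relation, whose cost is thus at most $1+2\epsilon$. ∎

### 3.2. Packings and weights

A *packing* $\mathcal P$ on a standard p.m.p. $\Gamma$-space $(X,\mathbb P)$ assigns to each $\omega\in X$, measurably and equivariantly, a family $\mathcal P(\omega)$ of disjoint nonempty subsets of $\Gamma$. These subsets are its *cells*. We write $[g]$ for the cell containing $g$, with $[g]=\varnothing$ if there is none. The space
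$$Z(\mathcal P)=\{(\omega,C):C\in\mathcal P(\omega)\}$$
carries the measure $\mathbb P\times\text{counting}$, which is preserved by the action $g(\omega,C)=(g\omega,gC)$.

* A *weight* on $\mathcal P$ is a nonzero element $\xi\in L^1(Z(\mathcal P))_+$.
* A weight is *full* if $\sum_C\xi(\omega,C)=1$ almost surely. The full weights form a convex $\Gamma$-invariant set $\operatorname{Full}(\mathcal P)$.
* The packing is *$\delta$-cheap* if some p.m.p. extension of $X$ carries an equivariant random graph of cost at most $\delta$ in which every cell lies in a single component.
* The packing has *finite contact* if, almost surely, $C\cap C'u$ is finite for all distinct cells $C,C'$ and all $u\in\Gamma$.

**Lemma 3.2.** *If $\mathcal P$ is $\delta$-cheap and $\xi$ is a full weight, then*
$$\kappa(S)\le1+\delta+\sum_{s\in S}\|s\xi-\xi\|_1 .$$

*Proof.* Work on an extension carrying the cheap graph. We sample cells using the consistent coupling of [KT].

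Give each cell $C$ an independent unit-intensity Poisson process on $[0,1]\times[0,\infty)$. Call a point $(a,\tau)$ of this process *eligible for $g$* if $a\le(g\xi)(\omega,C)$. The points eligible for $g$ arrive at total rate one in the time $\tau$. Let $C(g)$ be the cell carrying the earliest of them. This rule is equivariant.

If the earliest point eligible for $e$ or $s$ is eligible for both, then $C(e)=C(s)$. Hence
$$\mathbb P\big(C(e)\ne C(s)\mid\omega\big)\le\frac{\sum_C|\xi-s\xi|(\omega,C)}{\sum_C\max(\xi,s\xi)(\omega,C)}\le\sum_C|\xi-s\xi|(\omega,C).$$

Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$. Add to the cheap graph an edge from each $g$ to the first $g\gamma_j$ that lies in $C(g)$, omitting loops. By mass transport, this costs at most $1$. For $s\in S$, also add the edge $\{g,gs\}$ whenever $C(g)\ne C(gs)$. This costs at most $\sum_s\|s\xi-\xi\|_1$. The resulting invariant graph connects $e$ to every $s\in S$. ∎

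**Lemma 3.3.** *Suppose $\kappa(S)\ge1+2\delta$ with $\delta>0$, and let $(\mathcal P_j)$ be countably many $\delta$-cheap packings. Let $U\subset\partial\Gamma$ be a bi-invariant Borel set. Suppose there is a Borel map*
$$\sigma:U\to\bigsqcup_j\operatorname{Full}(\mathcal P_j),\qquad\sigma(sxu)=s\,\sigma(x)\quad(s,u\in\Gamma).$$
*Then $\mathfrak m(U)=0$ for every boundary mean $\mathfrak m$.*

*Proof.* Let $E$ be the $\ell^1$-direct sum of the real spaces $L^1(Z(\mathcal P_j))$. An element $\xi$ of the convex hull of all full weights has the form $\sum_j\lambda_j\xi_j$, where $\xi_j\in\operatorname{Full}(\mathcal P_j)$, $\lambda_j\ge 0$ and $\sum_j\lambda_j=1$. By Lemma 3.2,
$$\sum_{s\in S}\|s\xi-\xi\|=\sum_j\lambda_j\sum_{s\in S}\|s\xi_j-\xi_j\|_1\ge\delta .$$
So the tuples $(s\xi-\xi)_{s\in S}$ form a convex set that misses the open $\delta$-ball of $E^S$ with the sum norm. By the Hahn–Banach theorem, there are $f_s\in E^*$ with $\sum_sf_s(s\xi-\xi)\ge\delta$ for all such $\xi$.

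Put $h_s=f_s\circ\sigma$ on $U$ and $h_s=0$ elsewhere. These are right-invariant bounded Borel functions, and
$$\sum_{s\in S}\big(h_s(sx)-h_s(x)\big)\ge\delta1_U(x).$$
Applying $\mathfrak m$ gives $0\ge\delta\,\mathfrak m(U)$. ∎

**Lemma 3.4.** *Let $\mathcal P$ have finite contact. There is a Borel map $x\mapsto\xi_x$ from $\partial\Gamma$ to $L^1(Z(\mathcal P))_+$ such that $\xi_{sxu}=s\xi_x$ and*
$$\lim_{y\to x}\mathbb P\big([e]=[y]\ne\varnothing\big)\le\|\xi_x\|_1\le1 .$$

*Proof.* For finite $T\subset\Gamma$, let $I_T(\omega,C)$ be the indicator that $C$ meets $T$. Then $\int I_T\le|T|$. In $L^\infty(Z(\mathcal P))$ define
$$\xi_{x,T}=\text{weak*-}\lim_{y\to x}I_{yT},\qquad\xi_x=\sup_T\xi_{x,T}.$$
The functions $\xi_{x,T}$ increase with $T$. Since $\xi_{sxu,T}=s\xi_{x,uT}$, we have $\xi_{sxu}=s\xi_x$.

Fix finite sets $T$ and $T'$. By finite contact, for almost every $\omega$ there are only finitely many $y$ such that $yT$ meets two distinct cells. Moreover, at most $|T'|$ cells meet $T'$. Dominated convergence gives
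$$\int I_{T'}\,\xi_{x,T}\le\limsup_{y\to\infty}\mathbb E\,\#\{C: C\text{ meets both }T'\text{ and }yT\}\le1 .$$
Letting $T,T'\uparrow\Gamma$ yields $\|\xi_x\|_1\le1$. The lower bound is the value of this integral for $T=T'=\{e\}$.

Finally, let $\phi$ be bounded and supported where some $I_{T'}$ equals $1$. Then $x\mapsto\int\phi\,\xi_x$ is a pointwise limit of a sequence of continuous functions. Countably many such $\phi$ separate the points of the separable space $L^1$, and hence generate its Borel structure. So $x\mapsto\xi_x$ is Borel. ∎

### 3.3. The construction

The weights $\xi_x$ need not be full. Part (c) of the next proposition repairs this.

**Proposition 3.5.** *Let $F\subset\Gamma$ be finite and nonempty, let $\delta>0$, and put $p=\min\{\frac12,\frac\delta{2|F|}\}$. There are $\delta$-cheap packings $\mathcal P_0,\mathcal P_1,\dots$ with finite contact such that the following hold for $\mathcal P_n$, $n\ge1$.*

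(a) *$\mathbb P([g]\ne\varnothing,\ [h]\ne\varnothing)\ge p^2$ for all $g,h\in\Gamma$.*

(b) *$\mathbb P([g]\ne[gf])\le(1-p^2)^{n-1}$ for all $g\in\Gamma$ and $f\in F$.*

(c) *There is an equivariant Borel map from the set of weights on $\mathcal P_n$ to $\mathcal F_n:=\bigsqcup_{j=0}^n\operatorname{Full}(\mathcal P_j)$.*

*Proof.* **Partitioning a set.** Choose $\eta:\Gamma\setminus\{e\}\to(0,1)$ with $\eta(u)=\eta(u^{-1})$ and $\sum_u\eta(u)\le\delta$. Let $G$ be the random graph containing each edge $\{g,h\}$ independently with probability $\eta(g^{-1}h)$. Its cost is at most $\delta/2$.

For a deterministic set $W\subset\Gamma$, let $G_W$ consist of the edges $\{g,gf\}$ with $g,gf\in W$ and $f\in F$. Declare $g,h\in W$ equivalent if they are connected in $G_W\cup G$ *with probability one*. The equivalence classes form a partition $\Pi(W)$ of $W$. It is a deterministic, Borel and equivariant function of $W$.

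Suppose $C\cap C'u$ were infinite for distinct classes $C,C'$. Then infinitely many potential edges would join $C$ to $C'$, each present in $G$ independently with probability $\eta(u)>0$. One of them would be present almost surely, which would force $C=C'$. So all these intersections are finite.

**The iteration.** Let $X_0$ be a point, and let $\mathcal P_0=\mathcal Q_0$ be the partition of $\Gamma$ into singletons. Suppose we have a p.m.p. space $X_{n-1}$ and an equivariant partition $\mathcal Q_{n-1}$ of $\Gamma$ defined on it.

Form an extension $X_n$ by marking each cell of $\mathcal Q_{n-1}$ independently with probability $p$. Let $W_n$ be the union of the marked cells, and set
$$\mathcal P_n=\Pi(W_n),\qquad\mathcal Q_n=\mathcal P_n\cup\{\text{unmarked cells of }\mathcal Q_{n-1}\}.$$
The graph $G$ is not part of $X_n$: the marks are the only new randomness.

The packing $\mathcal P_n$ has finite contact. Since $\mathbb P(e\in W_n)=p$, the graph $G_{W_n}$ has cost at most $p|F|\le\delta/2$. Adding an independent copy of $G$ shows that $\mathcal P_n$ is $\delta$-cheap.

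**Proof of (a) and (b).** Conditionally on $X_{n-1}$, the probability that $g,h\in W_n$ is $p$ or $p^2$. This gives (a).

Suppose $g$ and $gf$ share a cell of $\mathcal Q_{n-1}$. If it is marked, they share a cell of $\mathcal P_n$. If it is unmarked, then $[g]=[gf]=\varnothing$. In both cases $[g]=[gf]$, and the two points share a cell of $\mathcal Q_n$.

If instead they lie in different cells of $\mathcal Q_{n-1}$, then with probability $p^2$ both cells are marked, and the points then share a cell of $\mathcal Q_n$. By induction, $\mathcal Q_n$ separates $g$ from $gf$ with probability at most $(1-p^2)^n$. This proves (b).

**Proof of (c).** We construct, by induction on $n$, equivariant Borel maps to $\mathcal F_n$ from each of the following spaces:

* $(1_n)$ the nonconstant functions in $L^2(X_n)$;
* $(2_n)$ the weights on $\mathcal P_n$;
* $(3_n)$ the weights on $\mathcal Q_n$.

For $n=0$, the first space is empty, and in the other two we divide by the norm. Now let $n\ge1$.

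$(1_n)$ If $f\in L^2(X_{n-1})$, use $(1_{n-1})$. Otherwise put
$$\chi_C=\frac{1_{\{C\text{ marked}\}}-p}{\sqrt{p(1-p)}}$$
and take the Fourier–Walsh expansion of $f$ conditionally on $\omega\in X_{n-1}$:
$$f=\sum_{\mathcal A\subset\mathcal Q_{n-1}(\omega)\text{ finite}}\hat f(\omega,\mathcal A)\prod_{C\in\mathcal A}\chi_C .$$
Define
$$\xi(\omega,C)=\sum_{\mathcal A\ni C}\frac{|\hat f(\omega,\mathcal A)|^2}{|\mathcal A|}.$$
Its integral is $\|f-\mathbb E(f\mid X_{n-1})\|_2^2$, which is finite and positive. So $\xi$ is a weight on $\mathcal Q_{n-1}$, and we apply $(3_{n-1})$ to it.

$(2_n)$ Given $\xi$, put $M(\omega)=\sum_C\xi(\omega,C)$. If $M>0$ almost surely, take the full weight $\xi/M$. Otherwise $1_{\{M>0\}}$ is nonconstant, and we apply $(1_n)$ to it.

$(3_n)$ If $\xi$ has nonzero restriction to $Z(\mathcal P_n)$, apply $(2_n)$ to that restriction. Otherwise $\xi$ is supported on the unmarked cells of $\mathcal Q_{n-1}$. Extend it by zero to the marked cells and integrate out the marks. This gives a weight on $\mathcal Q_{n-1}$, to which we apply $(3_{n-1})$.

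All case distinctions are invariant and Borel. Each elementary operation is equivariant, and is either norm-continuous or a pointwise limit of norm-continuous maps. For instance, $\xi/M=\lim_k\xi/(M+1/k)$ and $1_{\{M>0\}}=\lim_k\min(kM,1)$. The resulting maps are therefore Borel. ∎

### 3.4. Proof of Theorem A

Suppose that $\operatorname{cost}(\Gamma)>1$ and that $\Gamma$ has a boundary mean $\mathfrak m$. Infinite amenable groups have cost one, so $\Gamma$ is nonamenable. By Lemma 3.1, there are $S$ and $\delta>0$ with $\kappa(S)\ge1+2\delta$.

Choose nonempty finite sets $F_i\uparrow\Gamma$. Apply Proposition 3.5 to $(F_i,\delta)$, obtaining a number $p_i$ and packings $\mathcal P^i_n$. Choose $n_i\ge1$ with
$$(1-p_i^2)^{n_i-1}\le p_i^2/i.$$
Let $\xi_x^i$ be given by Lemma 3.4 for $\mathcal P^i_{n_i}$, and set
$$U=\{x\in\partial\Gamma:\xi_x^i\ne0\text{ for some }i\}.$$
This set is Borel and bi-invariant.

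**The set $U$ has mean zero.** For $x\in U$, take the least $i$ with $\xi^i_x\ne0$. This index is unchanged by left and right translation of $x$. Applying the map of Proposition 3.5(c) to $\xi_x^i$ gives a map $\sigma$ as in Lemma 3.3. Hence $\mathfrak m(U)=0$.

**Its complement has mean zero.** Fix $i$ and work with $\mathcal P^i_{n_i}$. For distinct cells $C,C'$, let $\mu(C,C')$ be the uniform probability measure on $C\cap C'\gamma_j$, where $j$ is least such that this set is nonempty. The set is finite by finite contact, and $\mu(sC,sC')=s\mu(C,C')$. Put $\mu(C,C')=0$ if the two arguments are equal or one is empty.

Define $b_i(y)=\mathbb E\,\mu([e],[y])$. By invariance, $sb_i(y)=\mathbb E\,\mu([s],[sy])$. For $s,u\in F_i$, part (b) gives
$$\|b_i(syu)-sb_i(y)\|_1\le2\mathbb P([e]\ne[s])+2\mathbb P([sy]\ne[syu])\le4p_i^2/i .$$
Part (a) gives
$$\|b_i(y)\|_1\ge p_i^2-\mathbb P([e]=[y]\ne\varnothing).$$
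For $x\notin U$, Lemma 3.4 therefore yields $\lim_{y\to x}\|b_i(y)\|_1\ge p_i^2$. By Lemma 2.1, $\mathfrak m(\partial\Gamma\setminus U)=0$.

These two conclusions contradict $\mathfrak m(1)=1$. ∎

## 4. Quasi-cocycles: proof of Theorem B

Let $c:\Gamma\to\mathcal H$ be as in the theorem, and put $D=\sup_{g,h}\|c(gh)-c(g)-\pi(g)c(h)\|$. Passing to the subrepresentation generated by $c(\Gamma)$, we may assume that $\mathcal H$ is separable. Suppose $\mathfrak m$ is a boundary mean. We have
$$\|c(gyu)-\pi(g)c(y)\|\le\|c(g)\|+\|c(u)\|+2D.\tag{4.1}$$
Hence the open set $U=\{x\in\partial\Gamma:\lim_{y\to x}\|c(y)\|<\infty\}$ is bi-invariant.

For $x\in U$, let $\xi(x)$ be the weak limit of $c(y)$ as $y\to x$. This map is weakly continuous, hence Borel. Since $\pi(y)c(u)\to0$ weakly,
$$\|\xi(xu)-\xi(x)\|\le D,\qquad\|\xi(gx)-c(g)-\pi(g)\xi(x)\|\le D.$$

Let $\zeta(x)$ be the vector of least norm in the closed convex hull of $\{\xi(xu):u\in\Gamma\}$. It is the limit of the corresponding vectors for finite convex hulls, so $\zeta$ is Borel. It is right-invariant, and $\|\zeta(x)-\xi(x)\|\le D$. Thus
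$$\|\zeta(gx)-c(g)-\pi(g)\zeta(x)\|\le3D.\tag{4.2}$$

Put $U_R=\{x\in U:\|\zeta(x)\|\le R\}$. By (4.2), $gU_R\cap U_R=\varnothing$ whenever $\|c(g)\|>2R+3D$. Since $c$ is unbounded, we can inductively choose $g_1,g_2,\dots$ with $\|c(g_i^{-1}g_j)\|>2R+3D$ for $i<j$. The sets $g_iU_R$ are then disjoint, so $\mathfrak m(U_R)=0$ for every $R$.

For $v\ne0$ put $\omega_v(T)=\langle Tv,v\rangle/\|v\|^2$, and let $\omega_0$ be any fixed state. For $v\neq 0$ we have $\|\omega_v-\omega_{v'}\|\le4\|v-v'\|/\|v\|$. For $T\in\mathbb B(\mathcal H)$ define
$$\Psi(T)(x)=\begin{cases}\omega_{\zeta(x)}(T),&x\in U,\\ \lim_{y\to x}\omega_{c(y)}(T),&x\notin U.\end{cases}$$
The map $\Psi$ is unital and positive. Its values are Borel, and they are right-invariant by (4.1) and the right invariance of $\zeta$.

Consider the difference
$$\Psi(\pi(g)T\pi(g)^*)(gx)-\Psi(T)(x).$$
It vanishes outside $U$, by (4.1). On $U\setminus U_R$ its absolute value is at most $4\|T\|(\|c(g)\|+3D)/R$, by (4.2). Since $\mathfrak m(U_R)=0$ for every $R$, the state $\mathfrak m\circ\Psi$ is $\operatorname{Ad}\pi(\Gamma)$-invariant. This contradicts nonamenability of $\pi$. ∎

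## 5. Bernoulli shifts: proof of Theorem C

The proof is modelled on Popa's spectral gap argument [P2]. We obtain exact right invariance on the boundary by deforming only finitely many coordinates at a time.

### 5.1. Setting and Popa's criterion

Let $H\le\Gamma$ be the given subgroup. First take $X=\mathbb R^\Gamma$ with the product Gaussian measure. Let $w:\Gamma\times X\to\mathcal V$ be a cocycle, where $\mathcal V$ is a closed subgroup of $\mathcal U(N)$ and $N$ is tracial with separable predual. Set
$$B=L^\infty(X)\,\overline\otimes\,N\ \subset\ \widetilde B=L^\infty(X\times X)\,\overline\otimes\,N,$$
where $B$ depends on the first variable. Let $\sigma$ be the diagonal shift action. The unitaries $w_g(\omega)=w(g,g^{-1}\omega)$ satisfy $w_{gh}=w_g\sigma_g(w_h)$.

For $J\subset\Gamma$, let $\alpha_t^J$ be the automorphism of $\widetilde B$ that rotates the coordinate pair $(\omega_j,\omega'_j)$ through the angle $t$ for each $j\in J$. Then $\sigma_g\alpha_t^J=\alpha_t^{gJ}\sigma_g$. For $v\in\mathcal U(B)$ put
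$$D_t^J(v)=\|\alpha_t^J(v)-v\|_2,\qquad D_t=D_t^\Gamma .$$
The flow $\alpha^\Gamma_t$ is the usual s-malleable deformation of this mixing action.

**Popa's criterion** [P1]. *If $H\le\Gamma$ is infinite and wq-normal, and*
$$\lim_{t\to0}\ \sup_{g\in H}D_t(w_g)=0,\tag{5.1}$$
*then $w$ is cohomologous, as a $\mathcal V$-valued cocycle, to a homomorphism.*

This is what the proof of [P1, Theorem 0.1] establishes: relative property (T) is used there only to supply (5.1). The criterion is applied in the same way in [P2] and [D]. We now prove (5.1).

### 5.2. Basic estimates

Assume $0<t<\pi/2$. Let $h_n$ be the normalized Hermite products, indexed by finitely supported maps $n:\Gamma\to\mathbb N_0$. Write $n(J)=\sum_{j\in J}n(j)$ and $|n|=n(\Gamma)$. Mehler's formula gives $E_B\alpha_t^J(h_n)=(\cos t)^{n(J)}h_n$. Thus, for a unitary $v=\sum_nh_n\otimes v_n$ in $B$,
$$D_t^J(v)^2=2\sum_n\big(1-(\cos t)^{n(J)}\big)\|v_n\|_2^2.\tag{5.2}$$
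In particular, $D_t^J(v)$ increases with $t$ and with $J$.

Choose a left $H$-equivariant map $r:\Gamma\to H$. Expand $z\in\mathcal U(\widetilde B)$ in the second variable as $z=\sum_nz_nh_n(\omega')$, with $z_n\in L^2(B)$. Regarding $n/|n|$ as a probability measure on $\Gamma$, define
$$b(z)=\sum_{n\ne0}\|z_n\|_2^2\ r_*(n/|n|)\in\ell^1(H)_+ .$$
For $v,v'\in\mathcal U(B)$ and $s\in H$ we have
$$b(vzv')=b(z),\qquad b(\sigma_sz)=s\,b(z),\qquad\|b(z)-b(z')\|_1\le2\|z-z'\|_2 .$$
The last estimate follows from the Cauchy–Schwarz inequality.

For $y\in H$ put $b_t^J(y)=b(\alpha_t^J(w_y))$. Since $\|b(z)\|_1=1-\|E_Bz\|_2^2$, Mehler's formula and (5.2) give
$$\|b_t^J(y)\|_1\ge\tfrac12D_t^J(w_y)^2.\tag{5.3}$$
The cocycle identity gives
$$\alpha_t^{sJ}(w_{syu})=\alpha_t^{sJ}(w_s)\ \sigma_s(\alpha_t^Jw_y)\ \sigma_{sy}(\alpha_t^{y^{-1}J}w_u).$$
Replacing the outer factors by $w_s$ and $\sigma_{sy}(w_u)$, we obtain, for $s,y,u\in H$,
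$$\|b_t^{sJ}(syu)-s\,b_t^J(y)\|_1\le2D_t(w_s)+2D_t^{y^{-1}J}(w_u).\tag{5.4}$$

### 5.3. Uniform convergence

Let $\mathfrak m$ be a boundary mean for $H$. For $x\in\partial H$ put
$$\theta(x)=\lim_{t\downarrow0}\lim_{y\to x}D_t(w_y).$$
This Borel function is bi-invariant, because $|D_t(w_{syu})-D_t(w_y)|\le D_t(w_s)+D_t(w_u)$. By (5.3) and (5.4), Lemma 2.1 applies to the maps $b_{1/i}^\Gamma$ on the set $\{\theta>0\}$. Hence $U=\{\theta=0\}$ has mean one.

**Claim.** *Fix $x\in U$, $t$ and $\epsilon>0$. There is a finite set $J_0$ such that $\lim_{y\to x}D_t^J(w_y)\le\epsilon$ for every finite $J$ disjoint from $J_0$.*

Otherwise there are disjoint finite sets $J_1,J_2,\dots$ for which these limits exceed $\epsilon$. Put $\rho_k(y)=\sum_{|n|>k}\|(w_y)_n\|_2^2$. If $|n|\le k$, then the support of $n$ meets at most $k$ of the $J_i$. So (5.2) gives
$$\sum_{i=1}^mD_t^{J_i}(w_y)^2\le2k+2m\rho_k(y).$$
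Letting $y\to x$ and then $m\to\infty$ yields $2\lim_{y\to x}\rho_k(y)\ge\epsilon^2$ for every $k$. On the other hand,
$$D_{t'}(w_y)^2\ge2\big(1-(\cos t')^k\big)\rho_k(y).$$
Letting $y\to x$, then $k\to\infty$, and then $t'\downarrow0$ gives $\theta(x)\ge\epsilon$. This contradiction proves the claim.

For $J\subset J'$ we have $\|\alpha_t^{J'}w_y-\alpha_t^Jw_y\|_2=D_t^{J'\setminus J}(w_y)$. By the claim, the limit over finite sets
$$\Phi_t(\phi)(x)=\lim_{J\uparrow\Gamma}\ \lim_{y\to x}\langle\phi,b_t^J(y)\rangle$$
exists for all $x\in U$ and $\phi\in\ell^\infty H$. Set $\Phi_t(\phi)=0$ outside $U$. The limit can be computed along a fixed exhausting sequence, so $\Phi_t(\phi)$ is Borel.

For finite $J$, formula (5.2) shows that $D_t^{y^{-1}J}(w_u)\to0$ as $y\to\infty$. Hence (5.4) gives
$$|\Phi_t(s\phi)(sxu)-\Phi_t(\phi)(x)|\le2\|\phi\|_\infty D_t(w_s).$$
Taking $s=e$ shows that $\Phi_t(\phi)$ is right-invariant. Taking $u=e$ shows that every cluster point of $\mathfrak m\circ\Phi_t$, as $t\to0$, is an invariant positive functional on $\ell^\infty H$. Since $H$ is nonamenable,
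$$\mathfrak m(\Phi_t(1))\longrightarrow0.$$

Finally, $w_g=w_{gy}\sigma_g(w_y)^*$ for $g,y\in H$. Together with (5.3), this gives
$$D_t^{gJ}(w_g)^2\le2D_t^{gJ}(w_{gy})^2+2D_t^J(w_y)^2\le4\|b_t^{gJ}(gy)\|_1+4\|b_t^J(y)\|_1 .$$
Let $y\to x\in U$, let $J\uparrow\Gamma$, and apply $\mathfrak m$. We obtain
$$\sup_{g\in H}D_t(w_g)^2\le8\,\mathfrak m(\Phi_t(1))\longrightarrow0 .$$
This is (5.1), and it proves the theorem for a diffuse base.

### 5.4. Arbitrary base

Let $X_0$ be any standard probability space. Pull a cocycle $w$ on $X_0^\Gamma$ back to $X_0^\Gamma\times\mathbb R^\Gamma$, which is a Bernoulli shift with diffuse base. We obtain a homomorphism $\rho$ and a measurable $\mathcal V$-valued map $a$ with
$$a(g\omega,g\eta)=w(g,\omega)\,a(\omega,\eta)\,\rho(g)^{-1}.$$
The function $\|a(\omega,\eta)-a(\omega,\eta')\|_2$ is invariant, hence constant by ergodicity. Two independent samples of a probability measure on a separable metric space are arbitrarily close with positive probability, so this constant is zero. Thus $a$ depends only on $\omega$, and it untwists $w$. ∎

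## 6. Higher degrees: proof of Theorem D

We impose relations that turn left multiplication on large finite sets into bounded right multiplication. Small cancellation keeps the presentation aspherical. The diagram argument follows Gersten's approach to equations over groups [Ge].

### 6.1. Labelled graphs

Let $\Theta$ be a disjoint union of finite connected graphs. A *labelling* assigns to each oriented edge $\varepsilon$ a letter or inverse letter $q(\varepsilon)$, with $q(\bar\varepsilon)=q(\varepsilon)^{-1}$. We use the following condition.

**(SC)** Non-backtracking paths have freely reduced labels. If a non-backtracking path has length at least one sixth of the girth of its component, then no other path in $\Theta$ has the same label.

Osajda [O, Theorem 2.7] proved the following. *Suppose $\Theta_k$ are finite connected graphs of bounded degree, with girth tending to infinity and with bounded ratio of diameter to girth. Then, after passing to a subsequence, $\bigsqcup_k\Theta_k$ has a labelling over a finite alphabet that satisfies (SC).*

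We need the usual planar consequence of (SC).

**Lemma 6.1.** *If $\Theta$ satisfies (SC), there is no nonempty finite connected graph $\Delta\subset S^2$, with loops and multiple edges allowed, carrying the following data.*

1. *The half-edges at each vertex, in clockwise order, are assigned the successive oriented edges of a nontrivial, cyclically non-backtracking closed path in $\Theta$.*
2. *If $\varepsilon,\varepsilon'$ are assigned to the two halves of an edge, then $q(\varepsilon')=q(\varepsilon)^{-1}$ and $\varepsilon'\ne\bar\varepsilon$.*

*Proof.* There is no face of length one, because labels are reduced. Call a corner *large* if its face has length at least three.

Consider $m$ consecutive half-edges at a vertex, separated only by faces of length two. They give a path $\varepsilon_1\cdots\varepsilon_m$. Their opposite halves give a different path $\bar\varepsilon'_1\cdots\bar\varepsilon'_m$ with the same label. By (SC), $m$ is less than one sixth of the relevant girth, and hence less than one sixth of the degree of the vertex. So every vertex has at least six large corners.

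Euler's formula now gives the contradiction
$$2=|V(\Delta)|+\sum_f\Big(1-\frac{|f|}2\Big)\le|V(\Delta)|-\frac16\sum_{|f|\ge3}|f|\le0 .\qquad∎$$

### 6.2. The group

Take the Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$, for large primes $p$, with respect to
$$\begin{pmatrix}1&2\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Their girth is at least a constant times $\log p$ [M]. They are expanders by Selberg's theorem, so their diameter is $O(\log p)$; see [L]. Osajda's theorem gives a subsequence $(\Theta_k)$ and an (SC) labelling $q$ of $\Theta=\bigsqcup_k\Theta_k$ over a finite alphabet $F$.

Let $V_k$ be the vertex set of $\Theta_k$. Orient each edge $\varepsilon$ from $\varepsilon_-$ to $\varepsilon_+$ as a Cayley edge, and give it a colour $\gamma(\varepsilon)\in\{y,z\}$ according to its generator. The edges of each colour define a permutation of $V_k$. In particular, $\Theta_k$ has $2|V_k|$ edges.

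Let $\mathcal B=F\sqcup\{a_v:v\in\bigsqcup_k V_k\}$. Assign to the elements $b\in\mathcal B\sqcup\{y,z\}$ distinct words $R_b$ from the list
$$\prod_{r=1}^{100}y\,z^{100j+r},\qquad j\ge1 .$$
The cycles labelled by these words satisfy (SC). Indeed, a cyclic subword containing two letters $y$ determines its position uniquely. Any other cyclic subword of the $j$-th word has length at most $200j+201$, while the word has length greater than $10^4j$.

Let $\Gamma$ have generators $t,y,z$ and $\mathcal B$, and relations
$$a_{\varepsilon_-}\,q(\varepsilon)\,a_{\varepsilon_+}^{-1}=t^{-1}\gamma(\varepsilon)\,t\qquad(\varepsilon\text{ an edge of }\Theta),\tag{6.1}$$
$$R_b=b\quad(b\in\mathcal B),\qquad R_y=t^{-1}yt,\qquad R_z=t^{-1}zt.\tag{6.2}$$
By (6.2), $\Gamma$ is generated by $t,y,z$.

Let $\Lambda$ be the kernel of the homomorphism $\Gamma\to\mathbb Z$ that sends $t$ to $1$ and all other generators to $0$. Take the corresponding infinite cyclic cover of the presentation complex and collapse its line of $t$-edges. The result is a presentation complex for $\Lambda$. Its generators are $b^{(i)}=t^ibt^{-i}$, for $b\in\mathcal B\sqcup\{y,z\}$ and $i\in\mathbb Z$. Its relations are
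$$a^{(i)}_{\varepsilon_-}\,q(\varepsilon)^{(i)}\,(a^{(i)}_{\varepsilon_+})^{-1}=\gamma(\varepsilon)^{(i-1)},\tag{6.3}$$
$$R_b^{(i)}=b^{(i)}\quad(b\in\mathcal B),\qquad R_y^{(i)}=y^{(i-1)},\qquad R_z^{(i)}=z^{(i-1)}.\tag{6.4}$$

Give $b^{(i)}$ *height* $2i$ for $b\in\mathcal B$, and give $y^{(i)},z^{(i)}$ height $2i+1$. The height of a relation is the largest height of its letters. In every relation, the letters of largest height are exactly those on the left side.

### 6.3. Asphericity

Call a van Kampen diagram or spherical diagram *reduced* if no edge occupies the same position of the same relator on both of its sides.

**Lemma 6.2.** *Consider a reduced van Kampen or spherical diagram over (6.3) and (6.4) with at least one face. If $h$ is the largest height of a face, then some boundary edge has height $h$. In particular, there is no reduced spherical diagram.*

*Proof.* Suppose no boundary edge has height $h$. Then every edge of height $h$ has faces of height $h$ on both sides. Form the graph dual to these faces and edges, and let $\Delta\subset S^2$ be a connected component.

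If $h$ is odd, one reads a word $R_b^{\pm1}$ around each vertex of $\Delta$. Reducedness gives condition 2 of Lemma 6.1 for the cycles labelled by the $R_b$. This is a contradiction.

Suppose $h$ is even. Each vertex of $\Delta$ corresponds to an edge $\varepsilon$ of $\Theta$. It has two half-edges dual to $a$-letters and one dual to an $F$-letter. The edges dual to $a$-letters therefore form disjoint circles. Going around a circle traces a closed path in $\Theta$, and this path is cyclically non-backtracking by reducedness.

In a face of type (6.3), both $a$-edges point towards the $F$-edge. Consequently, all $F$-half-edges along a circle leave it on the same side. Since $\Delta$ is connected, the other side is an open disc disjoint from $\Delta$.

Collapse the closure of each such disc to a point. The resulting graph satisfies condition 1 of Lemma 6.1 for $\Theta$. By reducedness, the two halves of each remaining edge come from different edges of $\Theta$, so condition 2 holds as well. This is again a contradiction. ∎

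We draw two consequences.

**(i)** A 2-complex with no reduced spherical diagram is aspherical [Ge]. So the presentation complex of $\Lambda$ is aspherical, and hence so is that of $\Gamma$.

**(ii)** Let $\Lambda_{\le0}$ be the group presented by the generators and relations of height at most $0$. Then $\Lambda_{\le0}\to\Lambda$ is injective. Indeed, a word in these generators that is trivial in $\Lambda$ bounds a reduced van Kampen diagram. By Lemma 6.2, all its faces have height at most $0$.

By (i), $\beta_2^{(2)}(\Gamma)$ is the von Neumann dimension of the kernel of the second cellular boundary map with coefficients in the group von Neumann algebra [Lü, Chapter 6]. The $2|V_k|$ relations (6.1) belonging to $\Theta_k$ involve at most $|V_k|+|F|+3$ generators. Additivity and monotonicity of dimension give
$$\beta_2^{(2)}(\Gamma)\ge|V_k|-|F|-3$$
for every $k$. Thus $\beta_2^{(2)}(\Gamma)=\infty$.

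### 6.4. An invariant state

There is a homomorphism $\Lambda_{\le0}\to\mathbb Z$ that sends $a_v^{(0)}$ to $k$ for $v\in V_k$, and all other generators to $0$. By (ii), the sets $\{a_v:v\in V_k\}$ are pairwise disjoint in $\Gamma$. They therefore leave every finite set as $k\to\infty$.

Let $m_0$ be a weak\* cluster point of the states
$$f\longmapsto\frac1{|V_k|}\sum_{v\in V_k}f(a_v)$$
on $\mathbb S(\Gamma)$. For $\gamma\in\{y,z\}$ and an edge $\varepsilon$ of colour $\gamma$, relation (6.1) reads
$$(t^{-1}\gamma t)\,a_{\varepsilon_+}=a_{\varepsilon_-}\,q(\varepsilon).$$
These edges define a permutation of $V_k$, and $q(\varepsilon)$ lies in the fixed finite set $F^{\pm1}$. By the definition of $\mathbb S(\Gamma)$, the state $m_0$ is invariant under $t^{-1}yt$ and $t^{-1}zt$.

Put $G_i=t^i\langle y,z\rangle t^{-i}$. By (6.2), $G_{i-1}\subset G_i$. The translate $t^im_0$ is $G_{i-1}$-invariant, and hence $G_0$-invariant for $i\ge1$. Any cluster point $m$ of $\frac1N\sum_{i=1}^Nt^im_0$ is thus invariant under $y$, $z$ and $t$. So $\Gamma$ is not properly proximal. This proves Theorem D for $n=2$.

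For $n>2$, take $\Gamma\times K$, where $K$ is a product of $n-2$ free groups of rank two. This group is finitely generated and has an $n$-dimensional classifying space. The Künneth formula [Lü, Chapter 6] gives $\beta_n^{(2)}(\Gamma\times K)=\infty$.

The state $f\mapsto m(f(\cdot,e))$ on $\mathbb S(\Gamma\times K)$ is $\Gamma$-invariant. It is also $K$-invariant, because $f(\cdot,u)-f(\cdot,e)\in c_0(\Gamma)$ for $u\in K$, and $m$ vanishes on $c_0(\Gamma)$. Hence $\Gamma\times K$ is not properly proximal. ∎

## References

[BIP] R. Boutonnet, A. Ioana, J. Peterson, *Properly proximal groups and their von Neumann algebras*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[D] C. Ding, *First $\ell^2$-Betti numbers and proper proximality*, Adv. Math. (2024); arXiv:2211.05951.

[FMW] M. Frączyk, S. Mellick, A. Wilkens, *Poisson–Voronoi tessellations and fixed price in higher rank*, arXiv preprint (2023).

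[G1] D. Gaboriau, *Coût des relations d'équivalence et des groupes*, Invent. Math. 139 (2000).

[G2] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002).

[Ge] S. M. Gersten, *Reducible diagrams and equations over groups*, in Essays in Group Theory, Springer, 1987.

[HO] M. Hull, D. Osin, *Induced quasicocycles on groups with hyperbolically embedded subgroups*, Algebr. Geom. Topol. 13 (2013).

[HP] T. Hutchcroft, G. Pete, *Kazhdan groups have cost 1*, Invent. Math. 221 (2020).

[KM] A. S. Kechris, B. D. Miller, *Topics in Orbit Equivalence*, Lecture Notes in Math. 1852, Springer, 2004.

[KT] J. Kleinberg, É. Tardos, *Approximation algorithms for classification problems with pairwise relationships*, J. ACM 49 (2002).

[L] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser, 1994.

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

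[M] G. A. Margulis, *Explicit constructions of graphs without short cycles and low density codes*, Combinatorica 2 (1982).

[O] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020); arXiv:1406.5015.

[OTY] D. Osin, K. Toyosawa, Z. Yang, *A paradoxical route from hyperbolic geometry to proper proximality*, arXiv:2609.21896.

[P1] S. Popa, *Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups*, Invent. Math. 170 (2007).

[P2] S. Popa, *On the superrigidity of malleable actions with spectral gap*, J. Amer. Math. Soc. 21 (2008).

[T1] R. D. Tucker-Drob, *Invariant means and the structure of inner amenable groups*, Duke Math. J. 169 (2020).

[T2] R. D. Tucker-Drob, *Vanishing of $\ell^2$-Betti numbers for inner amenable groups*, arXiv:2608.08150.
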